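\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\PGL}{PGL}
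\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\let\leq\leqslant
\let\geq\geqslant

\title[Campana points on the line with three marked points]{Manin's conjecture for Campana points on the line with three marked points over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of Campana points of bounded height on every log Fano orbifold line with three rational marked points. The base is a global function field of tame characteristic whose constant field is large in terms of the multiplicities. A variant of the argument counts the coprime squareful solutions of $x+y=z$ in $\bF_q[t]$ for every odd $q>625$.
\end{abstract}

\maketitle

This article concerns the Manin-type conjecture of Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite{PSTV} in the first case that is not toric: the projective line marked at $0$, $1$ and $\infty$ with multiplicities $m_0,m_1,m_\infty\geq2$. This orbifold is log Fano when
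\[
\chi=\frac1{m_0}+\frac1{m_1}+\frac1{m_\infty}-1
\]
is positive. Up to order, the multiplicities are then $(2,2,r)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, and $N=2/\chi$ equals $2r$, $12$, $24$ or $60$. Our main result is as follows; Theorem \ref{thm:main} is the precise form.

\begin{thmintro}\label{thm:A}
Assume that $\chi>0$. Let $K$ be a global function field of characteristic $p\nmid N$, whose constant field has cardinality $q$ larger than an explicit bound depending only on the $m_i$. Fix any integral model and any adelic height. There is $\eta>0$ such that the number of Campana points outside $K^p$ of height at most $q^B$ is
\[
c(B)\,q^{\chi B}+O\big(q^{(\chi-\eta)B}\big).
\]
The function $c$ is bounded and periodic. It is bounded below by a positive constant as soon as there are Campana points everywhere locally.
\end{thmintro}

The triple $(2,2,2)$ corresponds to Poonen's question \cite{Poo} on the equation $x+y=z$ in squareful numbers. In that case a variant of the proof gives a much smaller bound on $q$.

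\begin{thmintro}\label{thm:B}
Let $q>625$ be a power of an odd prime $p$. Consider the triples of non-zero coprime squareful polynomials $x,y,z\in\bF_q[t]$ of degree at most $B$, not all $p$-th powers, with $z$ monic and $x+y=z$. Their number is $c(B)\,q^{B/2}+O(q^{(1/2-\eta)B})$, where $\eta>0$ and $c$ is a periodic function lying between two positive constants.
\end{thmintro}

The proof starts from the descent of Darmon and Granville \cite{DG} and Beukers \cite{Beu}: each point lifts to a twist of one of Klein's covers of the line, and these twists are conics. For Campana points infinitely many twists contribute. Browning and Van Valckenborgh \cite{BVV} obtained their conjecture on squareful numbers by adding up the main terms of these conics. The difficulty lies with the twists whose ramification is comparable to the height. There are too many of them to allow even one point on each.

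We therefore treat all these twists at once. Their points lie on varieties defined by a trinomial relation between sections of line bundles. A deformation argument, close to the proof of the Mason--Stothers theorem, bounds the dimension of these varieties, and B\'ezout's inequality turns this into a bound on the number of points. The same bound controls the tail of the sieve used on the other twists. Bounding the number of curves through the dimension and the complexity of their moduli space is the method of Glas \cite{Gla}. The description of morphisms by sections subject to a relation, and the separation of a range where Riemann--Roch is exact from a range where an upper bound suffices, are as in Bourqui \cite{Bou}.

Over $\bQ$, the asymptotic formula conjectured in \cite{BVV} is open. That paper gives an upper bound with exponent $3/5$ in place of $1/2$, which Heath-Brown \cite{HB} has lowered slightly. Asymptotic formulas are known with four or more squareful summands \cite{Shu4,VV}, for split toric pairs \cite{PS}, and for a single spherical generalized Fermat equation \cite{AP}, where only finitely many twists occur. Wei \cite{Wei} proves weak approximation on log Fano orbifold lines over number fields. For the function field form of the problem see \cite{CLT,Fai}. We know of no earlier unconditional asymptotic formula with three marked points over any global field. Our argument needs $q$ to be large, and it says nothing about number fields.

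Section \ref{sec:lift} fixes the notation and describes the twists. Section \ref{sec:gen} proves a counting theorem for a general class of heights, Theorem \ref{thm:gen}. Section \ref{sec:main} checks that Campana points fall within this class. The variant leading to Theorem \ref{thm:B} is given in Section \ref{sec:sq}.

\section{Campana points and lifting to twists of the Klein cover}\label{sec:lift}

\subsection{Campana points and Manin's conjecture}\label{subsec:camp}
Let $k$ be a finite field of cardinality $q$ and characteristic $p$. Let $\cC$ be a smooth projective geometrically integral curve over $k$, with genus $g$, class number $h$ and function field $K$. We put
\[
c_K=\frac{h\,q^{2(1-g)}}{q-1}.
\]
For a place $v$ we write $K_v$ for the completion, $\cO_v$ for its ring of integers and $q_v=q^{\deg v}$. The absolute value of a uniformizer is $q_v^{-1}$. The degree of a finite set of places is the sum of their degrees. There are $O(q^d)$ effective divisors of degree $d$ on $\cC$. For $f\in\bP^1(K)$, we write $\deg f$ for the degree of the morphism $\cC\to\bP^1$, which is $0$ if $f$ is constant. The elements of $K\setminus K^p$ are the non-constant separable morphisms.

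Let $I=\{0,1,\infty\}$. We fix $(m_i)_{i\in I}$ with $m_i\geq2$ and $\chi>0$, and we put $m=\max m_i$. \emph{We assume throughout that $p\nmid N$.} In particular $p$ is odd and prime to the $m_i$. Implied constants may depend on $\cC$, on the $m_i$, and on the model and height under consideration.

Let $\dist_v$ be the chordal distance on $\bP^1(\overline{K}_v)$. We say that $f\in K_v\setminus\{0,1\}$ has \emph{contact} $(i,j)$, where $i\in I$ and $j\geq1$, if $\dist_v(f,i)=q_v^{-j}$. This happens for at most one pair $(i,j)$. For non-constant $f\in K$, it means that $v$ has multiplicity $j$ in the divisor $f^*(i)$.

Let $\Sigma_0$ be a finite set of places and let $\mathscr X$ be a regular proper flat model of $\bP^1_K$ over $\cC\setminus\Sigma_0$. A point of $\bP^1(K_v)$, with $v\notin\Sigma_0$, is a \emph{local Campana point} if, for each $i\in I$, its intersection multiplicity with the closure of $i$ in $\mathscr X$ is either $0$ or at least $m_i$. A \emph{Campana point} is a point of $\bP^1(K)$ which is a local Campana point at every $v\notin\Sigma_0$. By an \emph{adelic height} we mean the height given by a family of metrics on $\cO(1)$ whose ratios to the standard metrics are locally constant, and equal to $1$ for almost all $v$. The standard height of $f$ is $q^{\deg f}$.

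The conjecture of \cite{PSTV} predicts here the exponent $\chi$ and no logarithmic factor. As usual over a function field, the leading constant has to be replaced by a periodic function.

\begin{question}\label{ques}
Assume that there are local Campana points at every $v\notin\Sigma_0$. After removal of a thin set, is the number of Campana points of height at most $q^B$ asymptotic to $c(B)\,q^{\chi B}$, for a periodic function $c$ lying between two positive constants?
\end{question}

We shall remove only $\bP^1(K^p)$, which is the image of the Frobenius cover.

\subsection{Klein covers and their twists}\label{subsec:twists}
There is a separable morphism $\varphi:\bP^1_k\to\bP^1_k$ of degree $N$ which has ramification index $m_i$ at every point above $i\in I$ and is unramified elsewhere. Up to a permutation of $I$, one may take Klein's functions \cite{Kle}
\begin{gather*}
\frac{(z^r+1)^2}{4z^r},\qquad
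\frac{z^3(z^3+8)^3}{64\,(z^3-1)^3},\qquad
\frac{(z^8+14z^4+1)^3}{108\,z^4(z^4-1)^4},\\
-\frac{(z^{20}-228z^{15}+494z^{10}+228z^5+1)^3}{1728\,z^5(z^{10}+11z^5-1)^5},
\end{gather*}
which have good reduction at the primes not dividing $N$. By Abhyankar's lemma, the normalized fibre product of $\varphi$ with itself is \'etale over $\bP^1$. Hence $\varphi$ is geometrically Galois. Let $G\subset\PGL_{2,k}$ be its automorphism group, a finite \'etale group scheme of order $N$.

Let $F$ be $K$ or one of its completions. For $f\in F\setminus\{0,1\}$, the fibre $T_f=\varphi^{-1}(f)$ is a $G$-torsor over $F$. Twisting $\varphi$ by a $G$-torsor $T$ gives a conic $P_T$ over $F$ and a morphism $\varphi_T:P_T\to\bP^1_F$. Its fibre at $f$ is the scheme of isomorphisms from $T$ to $T_f$. This gives the lifting formula
\begin{equation}\label{eq:lift}
\#\{x\in P_T(F):\ \varphi_T(x)=f\}=
\begin{cases}\#\Aut(T)&\text{if }T\simeq T_f,\\0&\text{otherwise.}\end{cases}
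\end{equation}
Sums over torsors always run over representatives of the isomorphism classes.

\begin{lemma}\label{lm:torsors}
If $S$ is a set of places of degree $b$, there are at most $N^{2g+b+1}$ torsors over $K$ which are unramified outside $S$.
\end{lemma}

\begin{proof}
A cocycle of $\pi_1(\cC\setminus S)$ with values in $G(\bar k)$ is determined by its value on a lift of Frobenius and by its restriction to the geometric fundamental group. This restriction is a homomorphism to a group of order prime to $p$. The maximal prime-to-$p$ quotient of the geometric fundamental group is generated by $2g+b$ elements \cite[XIII, 2.12]{SGA1}.
\end{proof}

\subsection{Metrics on the twists}
Over $\overline{K}_v$ there is an isomorphism $P_T\simeq\bP^1$ which carries $\varphi_T$ to $\varphi$. It is unique up to $G(\bar k)$, and this group preserves the chordal distance and the standard norm on tangent vectors. Thus $P_T$ inherits a Galois-invariant distance $\dist_v$ and a Galois-invariant norm $\|\cdot\|_v$. The norm defines a measure $\tau_v=\|\partial_y\|_v\,dy$ on $P_T(K_v)$, where $y$ is any local coordinate and $\cO_v$ has volume $1$. A \emph{ball} is a set $\{x\in P_T(K_v):\dist_v(x,x_0)\leq r\}$ with $x_0\in P_T(K_v)$ and $0<r<1$.

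If $T$ is a torsor over $K$ and $\theta$ is a non-zero tangent vector at $x\in P_T(K)$, then
\begin{equation}\label{eq:height}
\prod_v\|\theta\|_v=q^{-\chi\deg\varphi_T(x)}.
\end{equation}
Indeed, view $x$ as a point of $\bP^1(\overline K)$, and let $\mathrm{ht}$ be the Weil height extending $\deg$. The left side is $q^{-2\,\mathrm{ht}(x)}$. Since $\varphi$ has constant coefficients, $\mathrm{ht}(\varphi(x))=N\,\mathrm{ht}(x)$.

\begin{lemma}\label{lm:local}
Let $T$ be a $G$-torsor over $K_v$ with $P_T(K_v)\neq\varnothing$.
\begin{enumerate}
\item If $T$ is unramified, the distance and the norm are those of a model of $P_T$ isomorphic to $\bP^1_{\cO_v}$. In particular $\tau_v(P_T(K_v))=1+q_v^{-1}$.
\item If $T$ is ramified, there are two points $\xi,\xi'\in P_T(K_v)$ above $I$, at distance $1$ from each other, such that $P_T(K_v)$ is the disjoint union of two balls with centres $\xi$ and $\xi'$. The distance from any other point to the centre of its ball is not in $q_v^{\bZ}$.
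\item Let $A$ be a ball and $\rho=\tau_v(A)$. Then $\rho<1$, and there is a $K_v$-isomorphism $y:P_T\to\bP^1$ such that
\[
A=\{|y|_v\leq1\},\qquad \|\partial_y\|_v=\rho\,\max(1,\rho|y|_v)^{-2}.
\]
\item The set $C_v(T;i,j)$ of those $x\in P_T(K_v)$ for which $\varphi_T(x)$ has contact $(i,j)$ is a disjoint union of at most $(q_v-1)N/m_i$ balls, each of measure $q_v^{-1-j/m_i}$. Whether it is empty depends only on $T$, $i$ and the class of $j$ modulo $m_i$.
\item For $f\in K_v\setminus\{0,1\}$, the torsor $T_f$ is ramified if and only if $f$ has a contact $(i,j)$ with $m_i\nmid j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The torsor extends to $\cO_v$, and twisting $\bP^1_{\cO_v}$ by it gives a smooth conic over $\cO_v$ with a section.

(2) Identify $P_T$ with $\bP^1$ over a separable closure. The Galois group acts by $x\mapsto g_\sigma\,\sigma(x)$, where $(g_\sigma)$ is a cocycle with values in $G(\bar k)$. On the inertia group this cocycle is a non-trivial homomorphism. Its image has order prime to $p$, so it is cyclic. In a suitable coordinate $z$ defined over $\bar k$, inertia therefore acts by $z\mapsto\psi(\sigma)\sigma(z)$, where $\psi$ is a non-trivial character with values in $\bar k^\times$.

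Let $\xi,\xi'$ be the points $z=0,\infty$. They are ramification points of $\varphi$, so they lie above $I$. They are the only points of $\bP^1(\bar k)$ fixed by inertia, so the pair $\{\xi,\xi'\}$ is Galois-stable. Any other rational point satisfies $\sigma(z)/z=\psi(\sigma)^{-1}$ on inertia. If $|z|_v$ were in $q_v^{\bZ}$, this ratio would reduce to $1$; hence $|z|_v\notin q_v^{\bZ}$. So every rational point is at distance less than $1$ from exactly one of $\xi$ and $\xi'$. Since rational points exist, $\xi$ and $\xi'$ are both rational. The values of $z$ at the other rational points form a coset of $K_v^\times$, and the assertion follows.

(3) Let $x_0$ and $r$ be a centre and a radius of $A$. By (1) and (2) there is $x_\infty\in P_T(K_v)$ at distance $1$ from $x_0$. Over $\overline K_v$ there is then a coordinate $z$ with zero $x_0$ and pole $x_\infty$ such that $\dist_v(x,x_0)=\min(1,|z|_v)$ and $\|\partial_z\|_v=\max(1,|z|_v)^{-2}$. The $K_v$-coordinates with the same zero and pole are the $y=z/a$, where $a$ runs over a coset of $K_v^\times$. Choose $a$ with $|a|_v\leq r$ as large as possible. Then $y$ has the stated properties, with $\rho=|a|_v$.

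(4) Since $\varphi$ has constant coefficients, the points $\xi$ above $i$ are at mutual distance $1$, and
\[
\dist_v(\varphi_T(x),i)=\prod_{\varphi_T(\xi)=i}\dist_v(x,\xi)^{m_i}.
\]
So $x\in C_v(T;i,j)$ if and only if $\dist_v(x,\xi)=q_v^{-j/m_i}$ for one of these $N/m_i$ points. This $\xi$ is unique, hence rational. Apply the proof of (3) with $x_0=\xi$ and $r=q_v^{-j/m_i}$. The sphere of radius $r$ is non-empty exactly when $r\in|a|_v\,q_v^{\bZ}$. It is then $\{|y|_v=1\}$, a union of $q_v-1$ balls of measure $r/q_v$.

(5) Take $T=T_f$ and a rational point above $f$. The assertion follows from (1), (2) and the proof of (4).
\end{proof}

\section{A class of heights on the marked line}\label{sec:gen}

We keep the notation of Section \ref{sec:lift}, and fix the following data:
\begin{itemize}
\item a finite set of places $\Sigma$;
\item for each $v\in\Sigma$, a locally constant function $\omega_v:\bP^1(K_v)\to[0,\infty]$;
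\item for each $i\in I$, a function $w_i:\bZ_{\geq1}\to[0,\infty]$.
\end{itemize}
For $v\notin\Sigma$ and $f\in K_v\setminus\{0,1\}$, put $\omega_v(f)=w_i(j)$ if $f$ has contact $(i,j)$, and $\omega_v(f)=0$ if $f$ has no contact. We study the function
\[
\cN(B)=\#\Big\{f\in K\setminus K^p:\ \deg f+\sum_v\omega_v(f)\deg v\leq B\Big\}.
\]
The value $\infty$ serves to forbid a local behaviour, and we agree that $q^{-\infty}=0$.

\begin{hyp}\label{hyp}
For every $i\in I$ one has $w_i(m_i)=0$, and $\chi\,w_i(j)+j/m_i>1$ for $1\leq j<m_i$.
\end{hyp}

Under this hypothesis, let $\kappa>0$ be the least of $1/(m(m+1))$ and of the numbers $(\chi\,w_i(j)+j/m_i-1)/j$, for $i\in I$ and $1\leq j<m_i$.

\begin{thm}\label{thm:gen}
Assume that Hypothesis \ref{hyp} holds and that $q>(216\,m^2)^{40/(\kappa\chi)}$. Then the series
\begin{equation}\label{eq:const}
\mathfrak S=c_K\sum_{T:\ P_T(K)\neq\varnothing}\frac1{\#\Aut(T)}\prod_v\,(1-q_v^{-1})\int_{P_T(K_v)}q_v^{-\chi\,\omega_v(\varphi_T(x))}\,d\tau_v(x)
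\end{equation}
converges, and for $B\geq1$ one has
\[
\cN(B)=c(B)\,q^{\chi B}+O\big(q^{(1-\kappa/40)\chi B}\big).
\]
The function $c$ has period $N$, its mean value is $\mathfrak S/(2\log q)$, and $\mathfrak S\leq(q^2-1)\,c(B)\leq q^2\,\mathfrak S$.
\end{thm}

The remainder of the section is devoted to the proof.

\begin{rem}
Let $M_i\subset\bZ_{\geq1}$ be any set with least element $m_i$. Taking $w_i=0$ on $M_i$ and $w_i=\infty$ elsewhere, one counts the points whose multiplicities at $i$ lie in $M_i$; these are $\mathcal M$-points in the sense of Moerman \cite{Moe}. Taking $w_i$ finite and periodic modulo $m_i$, one obtains raised heights on the root stack, in the sense of Darda and Yasuda \cite{DY}. Our method does not cover the case where one of the inequalities of Hypothesis \ref{hyp} becomes an equality. The highly ramified twists should then contribute to the main term.
\end{rem}

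\subsection{Preliminary estimates}
The first two statements do not involve the twists.

\begin{lemma}\label{lm:dim}
Let $n\geq1$. In $\Mor_n(\cC_{\bar k},\bP^1)$, the constructible set of separable morphisms $f$ of degree $n$ with $\#f^{-1}(I)\leq t$ is empty or has dimension at most $t-n+2g+1$.
\end{lemma}

\begin{proof}
We may assume that $\#f^{-1}(I)=t$, and fix the multiplicities $e_1,\dots,e_t$ and the images $i_1,\dots,i_t$ of these points. Let $W$ be the scheme of tuples $(f,P_1,\dots,P_t)$, with $f$ separable and the $P_a$ distinct, such that $f^*(i)=\sum_{i_a=i}e_aP_a$ for all $i\in I$. It suffices to bound the dimension of the tangent spaces of $W$. Let $t'$ be the number of indices with $p\mid e_a$, and put
\[
R=\sum_{p\nmid e_a}(e_a-1)P_a+\sum_{p\mid e_a}e_aP_a,\qquad \Lambda=f^*T_{\bP^1}(-R).
\]
Since $\sum e_a=3n$, we have $\deg\Lambda=t-t'-n$.

A tangent vector to $W$ consists of a section $\theta$ of $f^*T_{\bP^1}$ and of a displacement $u_a$ of each $P_a$. Take a local parameter $\pi$ at $P_a$ and a local coordinate at $i_a$, and write $f=U\pi^{e_a}$ with $U$ a unit. The first-order deformation $f+\epsilon\theta$ is a unit multiple of $(\pi-\epsilon u_a)^{e_a}$. Hence
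\[
\theta\equiv-e_au_aU\pi^{e_a-1}\pmod{\pi^{e_a}}.
\]
Thus $\theta$ is a section of $\Lambda$, and it determines $u_a$ when $p\nmid e_a$. The tangent space has dimension at most $h^0(\Lambda)+t'$.

The differential of $f$ is non-zero and vanishes along $R$. It gives a non-zero map $T_{\cC}\to\Lambda$, so $\deg\Lambda\geq2-2g$. Therefore $h^0(\Lambda)\leq\max(0,\deg\Lambda+1)\leq\deg\Lambda+2g+1$.
\end{proof}

\begin{prop}\label{prop:bezout}
For $i\in I$, fix an effective divisor $E_i$ and a finite non-empty set $J_i$ of positive integers. Put $\Delta=\max_i\sum_{j\in J_i}j$. Let $n\geq1$ and $d_{ij}\geq0$ be integers. The number of $f\in K\setminus K^p$ of degree $n$ for which there are effective divisors $D_{ij}$ of degrees $d_{ij}$ with
\[
f^*(i)=E_i+\sum_{j\in J_i}j\,D_{ij}\qquad(i\in I)
\]
is $O\big(\Delta^n\,q^{\sum d_{ij}-n}\big)$. The implied constant may depend on the $E_i$ and $J_i$, but not on $n$ or the $d_{ij}$.
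\end{prop}

\begin{proof}
There are $O(1)$ possibilities for the classes of the line bundles $L_{ij}\simeq\cO(D_{ij})$. Fix these bundles, together with isomorphisms from the three bundles $\cO(E_i)\otimes\bigotimes_jL_{ij}^{\otimes j}$ to one line bundle $M$ of degree $n$. For sections $s_{ij}$ of $L_{ij}$, let $x_i\in H^0(\cC,M)$ be the product of $\prod_js_{ij}^{\,j}$ and the canonical section of $\cO(E_i)$. If $s_{ij}$ has divisor $D_{ij}$, then $f=\alpha x_0/x_\infty$ and $f-1=\beta x_1/x_\infty$ for some $\alpha,\beta\in k^\times$. Fix $\alpha$ and $\beta$ as well. Then $(s_{ij})$ determines $f$, and it is a $k$-point of the algebraic set
\[
V=\{\alpha x_0-\beta x_1-x_\infty=0\}\subset\prod_{i,j}H^0(\cC_{\bar k},L_{ij}).
\]
It lies in the open subset $V^\circ$ where $x_0$ and $x_\infty$ have no common zero and their ratio is separable.

A given morphism allows only finitely many $(D_{ij})$. So the fibres of $V^\circ\to\Mor_n(\cC_{\bar k},\bP^1)$ have dimension at most $\sum\#J_i$. Every morphism in the image satisfies $\#f^{-1}(I)\leq\sum d_{ij}+\sum\deg E_i$. By Lemma \ref{lm:dim}, each irreducible component of $V$ which meets $V^\circ$ has dimension at most $\sum d_{ij}-n+O(1)$.

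The set $V$ is defined by $h^0(M)\leq n+1$ equations of degree at most $\Delta$. By B\'ezout's inequality \cite[Example 8.3.1]{Ful}, the degrees of its components add up to at most $\Delta^{n+1}$. Finally, an irreducible affine variety over $\bar k$ of dimension $r$ and degree $\delta$ has at most $\delta q^r$ points with coordinates in $k$. This follows by induction on $r$, by slicing along a non-constant coordinate.
\end{proof}

Next we count the points on one twist, uniformly in the twist.

\begin{defi}
A \emph{box} is a triple $\beta=(T,S,(A_v)_{v\in S})$. Here $S$ is a finite set of places, $T$ is a torsor over $K$ which is unramified outside $S$ and has $P_T(K)\neq\varnothing$, and $A_v$ is a ball in $P_T(K_v)$. A \emph{point} of $\beta$ is an $x\in P_T(K)$ lying in every $A_v$. Its \emph{degree} is $\deg\varphi_T(x)$. We put
\[
\vol(\beta)=c_K\prod_{v\in S}(1-q_v^{-1})\,\tau_v(A_v)\prod_{v\notin S}(1-q_v^{-2}).
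\]
\end{defi}

\begin{prop}\label{prop:count}
Let $\beta$ be a box. Put $b=\deg S$, and define $\lambda\geq0$ by $\prod_{v\in S}\tau_v(A_v)=q^{-\lambda}$.
\begin{enumerate}
\item The box has points, and their degrees all lie in one class $n_\beta$ modulo $N$.
\item For $n\geq1$ in this class, the number of points of degree $n$ is
\[
\vol(\beta)\,q^{\chi n}+O\big(2^b\,q^{\chi n/2+\lambda+b}\big).
\]
\item This number is also $O(1+q^{\chi n-\lambda})$.
\end{enumerate}
The implied constants depend only on $\cC$.
\end{prop}

\begin{proof}
We have $P_T\simeq\bP^1_K$, so $\beta$ has points by weak approximation. Twisting by $T$ gives a smooth model of $P_T$ over $\cC\setminus S$. At $v\in S$ we take the model $\bP^1_{\cO_v}$ with the coordinate $y$ of Lemma \ref{lm:local}(3). The local models correspond to lattices in $K_v^2$, which we may take to be standard for almost all $v$. We obtain a vector bundle $E$ of rank $2$ on $\cC$, whose line subbundles $L_x$ correspond to the points $x\in P_T(K)$. The condition $x\in A_v$ says that the fibre of $L_x$ at $v$ differs from one given line $\ell_v$, namely $y=\infty$.

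The tangent bundle of this model along $x$ has degree $\deg E-2\deg L_x$. Let $\|\cdot\|_{E,v}$ be the norm of the model. It equals $\|\cdot\|_v$ for $v\notin S$. For $v\in S$ we have $\|\partial_y\|_{E,v}=\max(1,|y|_v)^{-2}$. Thus $\|\cdot\|_v\geq\tau_v(A_v)\|\cdot\|_{E,v}$, with equality on $A_v$. By \eqref{eq:height},
\begin{equation}\label{eq:deg}
\deg E-2\deg L_x\geq\chi\deg\varphi_T(x)-\lambda
\end{equation}
for all $x\in P_T(K)$, with equality for the points of $\beta$. The degree $n$ of such a point therefore satisfies $\chi n-\lambda\in\deg E+2\bZ$. Since $\chi=2/N$, this proves (1). Inequality \eqref{eq:deg} also bounds the largest Harder--Narasimhan slope:
\[
\mu_{\max}(E)\leq\tfrac12(\deg E+\lambda).
\]

Let $n\geq1$ be in the class $n_\beta$, and put $u=\chi n/2$. Let $L$ run over the $h$ classes of line bundles of degree $\frac12(\deg E+\lambda)-u$. Then $E\otimes L^{-1}$ has degree $2u-\lambda$, and its slopes are at most $u$. The points of $\beta$ of degree $n$ correspond to the nowhere vanishing sections of the bundles $E\otimes L^{-1}$ which avoid every $\ell_v$, taken up to scalars.

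If all sections of $E\otimes L^{-1}$ lie in one line subbundle, then $L$ gives at most one point. Otherwise there is an injection $\cO^2\to E\otimes L^{-1}$, and so $h^0(E\otimes L^{-1})\leq2u-\lambda+2$. This proves (3).

For $S'\subset S$, let $E_{S'}\subset E$ be the subsheaf of sections whose value at each $v\in S'$ lies in $\ell_v$. It has degree $\deg E-\deg S'$. By M\"obius inversion, the number of points of degree $n$ is
\begin{equation}\label{eq:mob}
\frac1{q-1}\sum_L\sum_{S'\subset S}\sum_D(-1)^{\#S'}\mu(D)\big(q^{h^0(F)}-1\big),\qquad F=E_{S'}\otimes L^{-1}(-D),
\end{equation}
where $D$ runs over the effective divisors disjoint from $S$. Write $d=\deg D$. Then
\[
\deg F=2u-\lambda-\deg S'-2d,\qquad\mu_{\max}(F)\leq u-d,\qquad\mu_{\min}(F)\geq u-\lambda-b-d.
\]
Put $d_0=u-\lambda-b-2g+2$. There are three ranges.
\begin{itemize}
\item If $d>u$, then $h^0(F)=0$ and the term vanishes.
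\item If $d\leq u$ and $d<d_0$, then $H^1(F)=0$, so $h^0(F)=\deg F+2(1-g)$. For fixed $L$ and $S'$, the terms $-1$ contribute $O(q^u)$.
\item If $d_0\leq d\leq u$, then $h^0(F)\leq2(u-d+1)$. For fixed $L$ and $S'$, these terms contribute $O(q^{2u-d_0})=O(q^{u+\lambda+b})$.
\end{itemize}
Extending the sum of the terms $\mu(D)\,q^{\deg F+2(1-g)}$ from the second range to all $D$ also costs $O(q^{u+\lambda+b})$. After this extension, the sum over $L$, $S'$ and $D$ in \eqref{eq:mob} becomes
\[
c_K\,q^{2u-\lambda}\prod_{v\in S}(1-q_v^{-1})\prod_{v\notin S}(1-q_v^{-2})=\vol(\beta)\,q^{\chi n}.
\]
There are at most $2^b$ sets $S'$, and (2) follows.
\end{proof}

Let $\Theta(x)=q^{-2\{x/N\}}/(1-q^{-2})$, where $\{\cdot\}$ is the fractional part. The sum of $q^{\chi n}$ over all integers $n\leq Y$ in the class $n_\beta$ equals $\Theta(Y-n_\beta)\,q^{\chi Y}$. The terms with $n\leq0$ contribute $O(1)$. Hence, for $B\geq0$ and any real $Y\leq B$, the number of points of $\beta$ with degree in $[1,Y]$ is
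\begin{equation}\label{eq:cumul}
\vol(\beta)\,\Theta(Y-n_\beta)\,q^{\chi Y}+O\big(2^b\,q^{\chi B/2+\lambda+b}\big).
\end{equation}

\begin{lemma}\label{lm:insep}
Let $S$ be a set of places of degree $b$. The number of $f\in K^p\setminus k$ of degree at most $B$ such that $T_f$ is unramified outside $S$ is $O\big((2N)^b\,q^{\chi B/3}\big)$.
\end{lemma}

\begin{proof}
Write $f=f_1^p$, so that $\deg f_1\leq B/3$. The multiplicities of the contacts of $f$ are $p$ times those of $f_1$, and $p\nmid m_i$. By Lemma \ref{lm:local}(5), $T_{f_1}$ is unramified outside $S$. By Lemmas \ref{lm:torsors} and \ref{lm:local}(2), $f_1$ lifts to a point of one of $O((2N)^b)$ boxes. Now apply Proposition \ref{prop:count}(3).
\end{proof}

\subsection{Decomposition of the counting function}
A \emph{pattern} $\be$ is a finite set $S(\be)$ of places outside $\Sigma$, together with a pair $(i_v,j_v)$ for each $v\in S(\be)$, where $i_v\in I$, $j_v\geq1$ and $j_v\neq m_{i_v}$. It is \emph{divisible} if $m_{i_v}\mid j_v$ for all $v$. Inclusions, differences and disjoint unions of patterns have the obvious meaning. We put
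\[
|\be|=\sum_{v\in S(\be)}j_v\deg v,\qquad w(\be)=\sum_{v\in S(\be)}w_{i_v}(j_v)\deg v.
\]
For non-constant $f\in K$, let $\be(f)$ be the pattern formed by the contacts $(i,j)$ of $f$ outside $\Sigma$ with $j\neq m_i$. Put $\omega_\Sigma(f)=\sum_{v\in\Sigma}\omega_v(f)\deg v$. The inequality defining $\cN(B)$ reads $\deg f+\omega_\Sigma(f)+w(\be(f))\leq B$.

In what follows, $(\bd,\bd')$ always denotes a pair of patterns with disjoint supports, such that $w(\bd)<\infty$ and $\bd'$ is divisible. Its \emph{size} is $|\bd|+|\bd'|$. Let $\cN_{\bd,\bd'}(B)$ be the number of $f\in K\setminus K^p$ such that
\begin{equation}\label{eq:cond}
\bd\sqcup\bd'\subset\be(f),\qquad\be(f)\setminus\bd\text{ is divisible},\qquad\deg f+\omega_\Sigma(f)+w(\bd)\leq B.
\end{equation}
For given $f$ and $\bd$, the sum of $(-1)^{\#S(\bd')}$ over $\bd'\subset\be(f)\setminus\bd$ is $1$ if $\bd=\be(f)$, and $0$ otherwise. Hence
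\[
\cN(B)=\sum_{(\bd,\bd')}(-1)^{\#S(\bd')}\,\cN_{\bd,\bd'}(B),
\]
where only finitely many terms are non-zero. Put $\eps=\chi/20$. We write $\cN=\cN_{\rm princ}+\cN_{\rm err}$, where $\cN_{\rm princ}$ collects the pairs of size at most $\eps B$. The assumption on $q$ and the inequality $N\leq12m$ give
\begin{equation}\label{eq:q}
q^{\kappa\eps/2}>216\,m^2,\qquad q^{1/2}\geq q^{\kappa/2}>12N^2.
\end{equation}

\subsection{The term $\cN_{\rm err}$}
To keep $\Delta$ bounded in Proposition \ref{prop:bezout}, we cut the large multiplicities into pieces. Every $j\geq1$ is a sum of
\[
\ell_i(j)=\max\big(1,\lfloor j/(2m_i)\rfloor\big)
\]
elements of $J_i=\{1,\dots,4m_i-1\}$. The definition of $\kappa$ gives
\begin{equation}\label{eq:kappa}
\frac j{m_i}-\ell_i(j)\geq\kappa j\quad(j>m_i),\qquad
\chi\,w_i(j)+\frac j{m_i}-\ell_i(j)\geq\kappa j\quad(j\neq m_i).
\end{equation}

\begin{prop}\label{prop:err}
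One has $\cN_{\rm err}(B)=O\big(q^{(\chi-\kappa\eps/2)B}\big)$.
\end{prop}

\begin{proof}
Let $f$, of degree $n\leq B$, satisfy \eqref{eq:cond} for a pair of size greater than $\eps B$. Let $(i_v,j_v)$ run over all the contacts of $f$, and put $t=\sum_v\ell_{i_v}(j_v)\deg v$. We can write $f^*(i)=\sum_{j\in J_i}jD_{ij}$ with effective divisors $D_{ij}$ of total degree $t$. Since $\sum_v(j_v/m_{i_v})\deg v=(1+\chi)n$, we have
\[
t-n=\chi n-\sum_v\Big(\frac{j_v}{m_{i_v}}-\ell_{i_v}(j_v)\Big)\deg v.
\]
The coefficient of $\deg v$ is zero if $j_v=m_{i_v}$, and it is at least $-1$ for $v\in\Sigma$. Apply the second inequality of \eqref{eq:kappa} on $\bd$, and the first on the divisible pattern $\be(f)\setminus\bd$. We get
\[
t-n\leq\chi\,(n+w(\bd))-\kappa\,|\be(f)|+O(1)\leq(\chi-\kappa\eps)B+O(1).
\]
There are $O(B^{12m})$ possibilities for $n$ and the $\deg D_{ij}$, and here $\Delta\leq8m^2$. By Proposition \ref{prop:bezout}, the number of such $f$ is $O\big(B^{12m}(8m^2)^B\,q^{(\chi-\kappa\eps)B}\big)$. Each $f$ has at most $3n$ contacts, so it satisfies \eqref{eq:cond} for at most $3^{3n}\leq27^B$ pairs. We conclude by \eqref{eq:q}.
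\end{proof}

\subsection{The term $\cN_{\rm princ}$}
For $v\in\Sigma$ there are only finitely many $G$-torsors over $K_v$, because $p\nmid N$. For each of them, fix a finite partition of $P_T(K_v)$ into balls on which $\omega_v\circ\varphi_T$ is constant. A box \emph{over} a pattern $\be$ is a box $\beta=(T,\Sigma\cup S(\be),(A_v))$ such that:
\begin{itemize}
\item for $v\in\Sigma$, the ball $A_v$ belongs to the chosen partition;
\item for $v\in S(\be)$, it is one of the balls making up $C_v(T;i_v,j_v)$ in Lemma \ref{lm:local}(4).
\end{itemize}
Let $\omega_\Sigma(\beta)$ be the value of $\omega_\Sigma\circ\varphi_T$ on the points of $\beta$. We discard the boxes for which it is infinite. By \eqref{eq:lift} and Lemma \ref{lm:local}(5),
\[
\cN_{\bd,\bd'}(B)=\sum_{\beta\text{ over }\bd\sqcup\bd'}\frac{\cN_\beta\big(B-w(\bd)-\omega_\Sigma(\beta)\big)}{\#\Aut(T)},
\]
where $\cN_\beta(Y)$ counts the points $x$ of $\beta$ of degree at most $Y$ with $\varphi_T(x)\in K\setminus K^p$. Put
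\[
c_{\bd,\bd'}(B)=\sum_{\beta\text{ over }\bd\sqcup\bd'}\frac{\vol(\beta)}{\#\Aut(T)}\;q^{-\chi(w(\bd)+\omega_\Sigma(\beta))}\;\Theta\big(B-w(\bd)-\omega_\Sigma(\beta)-n_\beta\big).
\]

\begin{lemma}\label{lm:head}
The sum of $|\cN_{\bd,\bd'}(B)-c_{\bd,\bd'}(B)\,q^{\chi B}|$ over the pairs of size at most $\eps B$ is $O(q^{3\chi B/4})$.
\end{lemma}

\begin{proof}
Consider a pair of size $s$. By Lemmas \ref{lm:torsors} and \ref{lm:local}(4), there are $O(N^{2s}q^s)$ boxes over $\bd\sqcup\bd'$. Each has $b\leq s+O(1)$ and $\lambda\leq3s/2+O(1)$. By \eqref{eq:cumul} and Lemma \ref{lm:insep},
\[
\cN_{\bd,\bd'}(B)-c_{\bd,\bd'}(B)\,q^{\chi B}=O\big((2N^2)^s\,q^{\chi B/2+7s/2}\big).
\]
A pair of size $s$ is given by an effective divisor of degree $s$, with one of six labels at each place of its support. So there are $O(6^sq^s)$ such pairs. By \eqref{eq:q}, together they contribute $O(q^{\chi B/2+5s})$. Finally $5\eps=\chi/4$.
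\end{proof}

\begin{lemma}\label{lm:series}
The sum of $c_{\bd,\bd'}(B)$ over the pairs of size $s$ is $O(q^{-\kappa s/2})$, uniformly in $B$.
\end{lemma}

\begin{proof}
Let $S=S(\bd\sqcup\bd')$ and $b=\deg S\leq s$. By Lemmas \ref{lm:torsors} and \ref{lm:local}(4), and then by \eqref{eq:kappa} together with $\ell_i(j)\geq1$,
\[
c_{\bd,\bd'}(B)=O\Big(N^{2b}\,q^{-\chi w(\bd)}\prod_{v\in S}q_v^{-j_v/m_{i_v}}\Big)=O\big(N^{2b}\,q^{-b-\kappa s}\big).
\]
For given $b$ there are $O(q^b)$ choices of $S$, at most $2^s$ choices of the $j_v$, and at most $6^b$ choices of labels. The sum is thus $O\big((12N^2q^{-\kappa})^s\big)$, and we conclude by \eqref{eq:q}.
\end{proof}

It follows that the series
\[
c(B)=\sum_{(\bd,\bd')}(-1)^{\#S(\bd')}\,c_{\bd,\bd'}(B)
\]
converges absolutely and has period $N$. Proposition \ref{prop:err} and Lemmas \ref{lm:head} and \ref{lm:series} give the asymptotic formula of Theorem \ref{thm:gen}, since $\kappa\eps/2=\kappa\chi/40$.

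\subsection{The function $c$}
We carry out the summation over $\bd'$. Let $\beta'$ be a box over $\bd\sqcup\bd'$, with torsor $T$. Since $\bd'$ is divisible, $T$ is unramified on $S(\bd')$ by Lemma \ref{lm:local}(5). So $\beta'$ is obtained from a box $\beta$ over $\bd$ by adding balls $A_v$ for $v\in S(\bd')$. The points of $\beta'$ are points of $\beta$, hence $n_{\beta'}=n_\beta$. Moreover
\[
\vol(\beta')=\vol(\beta)\prod_{v\in S(\bd')}\frac{\tau_v(A_v)}{1+q_v^{-1}}.
\]
For $v\notin\Sigma\cup S(\bd)$, let $Z_v(T)$ be the union of the sets $C_v(T;i,am_i)$ with $i\in I$ and $a\geq2$. By Lemma \ref{lm:local}(4), $\tau_v(Z_v(T))\leq2Nq_v^{-2}<1$. We obtain
\[
c(B)=\sum_{\bd}\ \sum_{\beta\text{ over }\bd}\gamma(\bd,\beta)\;\Theta\big(B-w(\bd)-\omega_\Sigma(\beta)-n_\beta\big),
\]
with positive coefficients
\[
\gamma(\bd,\beta)=\frac{\vol(\beta)}{\#\Aut(T)}\;q^{-\chi(w(\bd)+\omega_\Sigma(\beta))}\prod_{v\notin\Sigma\cup S(\bd)}\Big(1-\frac{\tau_v(Z_v(T))}{1+q_v^{-1}}\Big).
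\]
Their sum is finite by Lemma \ref{lm:series}.

Each $\gamma(\bd,\beta)$ is $c_K/\#\Aut(T)$ times a product of local factors. The factor at $v$ is $(1-q_v^{-1})\int q_v^{-\chi\,\omega_v\circ\varphi_T}d\tau_v$, where the integral is over $A_v$ if $v\in\Sigma\cup S(\bd)$, and over $P_T(K_v)\setminus Z_v(T)$ otherwise. For fixed $T$ and $v$, these sets partition the locus where $\omega_v\circ\varphi_T$ is finite, up to finitely many points. Summing over $\bd$ and $\beta$ therefore gives $\sum\gamma(\bd,\beta)=\mathfrak S$.

Finally, $\Theta$ has mean value $1/(2\log q)$ and satisfies $1\leq(q^2-1)\Theta\leq q^2$. This completes the proof of Theorem \ref{thm:gen}.

\section{Campana points and proof of the main result}\label{sec:main}

\begin{thm}\label{thm:main}
Put $\eta=\chi/(40\,m(m+1))$, and assume that $p\nmid N$ and $q>(216\,m^2)^{1/\eta}$. Fix a model and an adelic height as in \S\ref{subsec:camp}. Then the number of Campana points in $K\setminus K^p$ of height at most $q^B$ is
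\[
c(B)\,q^{\chi B}+O\big(q^{(\chi-\eta)B}\big),
\]
where $c$ is bounded and has period $N$. If there are local Campana points at every $v\notin\Sigma_0$, then $c$ is bounded below by a positive constant. In particular the answer to Question \ref{ques} is positive.
\end{thm}

\begin{proof}
Choose $\Sigma\supset\Sigma_0$ so that the model and the metrics are the standard ones outside $\Sigma$. Put $w_i(j)=\infty$ for $j<m_i$ and $w_i(j)=0$ for $j\geq m_i$. Hypothesis \ref{hyp} holds, with $\kappa=1/(m(m+1))$.

The logarithm to base $q$ of the height has the form $\deg f+\sum_{v\in\Sigma}\omega_v(f)\deg v$, with real locally constant functions $\omega_v$. After a translation of $B$ we may assume that they are non-negative. Let $v\in\Sigma\setminus\Sigma_0$. Whether a point is a local Campana point depends only on its reduction modulo the $m$-th power of the maximal ideal of $\cO_v$. So these points form an open and closed set, and we redefine $\omega_v$ to be $\infty$ on its complement. The function $\cN(B)$ now counts the points in the statement, and Theorem \ref{thm:gen} applies.

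It remains to see that $\mathfrak S>0$ when there are local points. By weak approximation there is $f\in K\setminus k$ with $\omega_v(f)<\infty$ for all $v\in\Sigma$. Consider the term $T=T_f$ in \eqref{eq:const}. Its factors at $v\in\Sigma$ are positive. At an unramified place outside $\Sigma$ the factor is $1-q_v^{-2}$. At a ramified place outside $\Sigma$, the function $f$ has some contact $(i,j)$. Then $C_v(T;i,j+m_i)$ is non-empty by Lemma \ref{lm:local}(4), so the factor is positive there too.
\end{proof}

\begin{rem}
The number of elements of $K^p$ of degree at most $B$ has order of magnitude $q^{2B/p}$. If $p>N$ they are negligible, and nothing needs to be removed. If $m\leq p<N$, they are all Campana points for the standard model, and they outnumber the others.
\end{rem}

\begin{rem}
The constant \eqref{eq:const} is a sum of Euler products indexed by the twists, like the one conjectured in \cite{BVV}. Shute \cite{Shu} showed that such sums need not agree with the constant proposed in \cite{PSTV}. We do not compare \eqref{eq:const} with the refined prediction of \cite{CLTT}.
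\end{rem}

\section{Application to sums of squareful polynomials}\label{sec:sq}

We now take $m_0=m_1=m_\infty=2$, so that $\chi=1/2$ and $N=4$. For $\varphi$ we take the function $X^2/Z^2$ on the conic $X^2+Y^2=Z^2$. Then $G=\mu_2^2$. The torsors are the pairs $T=(a_0,a_1)\in(K^\times/K^{\times2})^2$, and $P_T$ is the conic $a_0X^2+a_1Y^2=Z^2$. The set $S_T$ of ramified places consists of those $v$ for which $v(a_0)$ or $v(a_1)$ is odd.

\begin{thm}\label{thm:sq}
Let $q>625$ be odd, and let $\Sigma$ be a finite set of places of $K$. There is $\eta>0$ such that the number of $f\in K\setminus K^p$ of degree at most $B$, for which $f$ and $1-f$ have no simple zero or pole outside $\Sigma$, is
\[
c(B)\,q^{B/2}+O\big(q^{(1/2-\eta)B}\big).
\]
The function $c$ has period $4$ and lies between two positive constants. Its mean value is
\[
\frac{c_K}{8\,\zeta_K(2)\log q}\sum_{T:\ P_T(K)\neq\varnothing}\ \prod_{v\in S_T\setminus\Sigma}\frac{2\,q_v^{-1/2}}{q_v+1}\ \prod_{v\in S_T\cap\Sigma}\frac{2\,q_v^{1/2}}{q_v+1}.
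\]
\end{thm}

Theorem \ref{thm:B} is the case $K=\bF_q(t)$ and $\Sigma=\{\infty\}$, with $f=x/z$. The proof differs from that of Theorem \ref{thm:gen} in two ways. No sieve is needed, and there are so few torsors that Proposition \ref{prop:count}(3) handles an intermediate range.

\begin{proof}
Let $T$ be a torsor with $P_T(K)\neq\varnothing$, and put $b=\deg(S_T\setminus\Sigma)$. At an unramified place all contacts have even multiplicity, so there is no condition. At $v\in S_T$ they have odd multiplicity, and by Lemma \ref{lm:local} the set $P_T(K_v)$ consists of two balls of measure $q_v^{-1/2}$. If $v\notin\Sigma$, excluding multiplicity $1$ leaves two balls of measure $q_v^{-3/2}$. We must therefore count, with weight $1/4$, the points of $2^{\#S_T}$ boxes, each with $\lambda=3b/2+O(1)$.

By Kummer theory, there are $O(4^{\#S})$ torsors unramified outside a set $S$. Also $\#S=o(\deg S)$ as $\deg S\to\infty$. So for every $\theta>0$, the total number of boxes with a given value of $b$ is $O_\theta(q^{(1+\theta)b})$. Since $q>5^4$, we can fix $\theta\in(0,1/4)$ with
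\begin{equation}\label{eq:theta}
5\,q^{-1/4+\theta/2}<1.
\end{equation}
Put
\[
c(B)=\tfrac14\sum_\beta\vol(\beta)\,\Theta(B-n_\beta),
\]
where $\beta$ runs over all these boxes. Those with a given $b$ contribute $O(q^{-b/4})$, so the series converges. The trivial torsor gives a positive term. The formula for the mean value follows from the definition of $\vol(\beta)$.

\emph{The range $b\leq B/20$.} Apply \eqref{eq:cumul} to each box, and remove the $p$-th powers by Lemma \ref{lm:insep}. For a given $b$, the errors add up to
\[
O\big(2^b\,q^{(1+\theta)b+B/4+5b/2}+8^b\,q^{b+B/6}\big)=O(q^{B/4+4b}).
\]
This range therefore contributes $c(B)\,q^{B/2}+O(q^{9B/20}+q^{B/2-B/80})$.

\emph{The range $B/20<b\leq(1/2-\theta)B$.} By Proposition \ref{prop:count}(3), its contribution is
\[
O\Big(\sum_bq^{(1+\theta)b}\big(B+q^{B/2-3b/2}\big)\Big)=O\big(B\,q^{(1-\theta)B/2}+q^{B/2-B/80}\big).
\]

\emph{The range $b>(1/2-\theta)B$.} Let $f$ have degree $n\leq B$. Write $f^*(i)=E_i+2D_{i2}+3D_{i3}$, where $E_i$ is the sum of the places of multiplicity $1$ and $D_{i3}$ is the sum of the other places of odd multiplicity. The $E_i$ are supported on $\Sigma$, so there are $O(1)$ choices for them. We have $\sum_i\deg D_{i3}\geq b$, and hence
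\[
\sum_{i,j}\deg D_{ij}-n\leq\frac{n-b}2\leq\Big(\frac14+\frac\theta2\Big)B.
\]
Proposition \ref{prop:bezout}, with $J_i=\{2,3\}$ and $\Delta=5$, bounds the contribution of this range by $O\big(B^4\,5^B\,q^{(1/4+\theta/2)B}\big)$. By \eqref{eq:theta}, this is $O(q^{(1/2-\eta)B})$ for some $\eta>0$.
\end{proof}

\end{document}
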